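\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\usepackage[margin=1.1in]{geometry}

\title{Jacobians, Prym varieties, and level structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
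\newtheorem*{definition}{Definition}
\newtheorem*{question*}{Question}

\begin{document}

\begin{abstract}
Let $g\geq21$ and $h<2g-2$. We prove that on the moduli space of genus $g$ curves with an arbitrary level structure, every non-constant holomorphic map to $\A_h$ is, up to isogeny and constant factors, either the Jacobian or the Prym variety of an unramified double cover. The bound on $h$ is sharp. This extends the rigidity theorems of Farb, Serv\'an and Zhong, which each concern one moduli space, to all level covers. It also shows, for $g\geq21$, that a conjecture of Zhong holds up to isogeny. We give an example showing that the isogeny is needed. The proof bounds the monodromy of a family along the boundary of moduli space, and then classifies the homomorphisms that obey this bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g$, with mapping class group $\Mod_g$ and Teichm\"uller space $\T_g$. Each finite index subgroup $\Gamma\leq\Mod_g$ determines a finite cover
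\[
\M_\Gamma\coloneqq\T_g/\Gamma
\]
of the moduli space $\M_g$. We call $\M_\Gamma$ a \emph{level cover} if $\Gamma$ contains the \emph{Torelli group} $\I_g$, the kernel of the action on $H_1(S;\Z)$. Examples include the moduli spaces of spin curves, of curves with an unramified abelian cover, and of curves with a full level $\ell$ structure. The last of these corresponds to the kernel $\Mod_g(\ell)$ of the action on $H_1(S;\Z/\ell)$.

Let $\A_h$ be the moduli space of principally polarized abelian varieties of dimension $h$. All maps are maps of complex orbifolds, so a holomorphic map to $\A_h$ is the same as a family of such varieties.

\begin{question*}
Which holomorphic maps $\M_\Gamma\to\A_h$ exist?
\end{question*}

The first example is the period map $J\colon\M_\Gamma\to\A_g$, which sends a curve to its Jacobian. Farb proved that $J$ is the only non-constant holomorphic map $\M_g\to\A_h$ when $g\geq3$ and $h\leq g$ \cite{Far24}, and proposed studying such rigidity on finite covers \cite[\S1]{Far23}. Morris has classified the families over $\M_{g,n}$ with $h\leq2g-1$ \cite{Mor26}. On finite covers there is a second classical construction.

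\begin{definition}[\textbf{Prym map}]
Let $\chi\colon H_1(S;\Z)\to\{\pm1\}$ be a non-trivial character fixed by $\Gamma$. The \emph{Prym map} $P_\chi$ sends a curve $C$ to the $(g-1)$-dimensional Prym variety of the double cover of $C$ determined by $\chi$. It defines a family over a finite cover of $\M_\Gamma$.
\end{definition}

Serv\'an proved the uniqueness of the Prym map on the moduli space of double covers, for $g\geq4$ and $h\leq g-1$ \cite{Ser22}. Zhong proved the uniqueness of $J$ for $h\leq g$ on the moduli space $R_g^{(3)}$ of unramified cyclic triple covers. Zhong also conjectured that for $g<h<2g-2$, every non-constant holomorphic map $R_g^{(3)}\to\A_h$ is the product of $J$ with a constant \cite{Zho26}.

In each of these results $\Gamma$ contains many non-separating Dehn twists, so braid relations are available. The group $\Mod_g(\ell)$ contains no such twist when $\ell\geq2$. A level structure also allows one to divide by finite subgroups, so a general answer has to be phrased in terms of the following relation.

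\begin{definition}[\textbf{Equivalence}]
Two families of abelian varieties are \emph{equivalent} if they become isogenous after passing to a finite cover of the base and multiplying each by a constant abelian variety.
\end{definition}

Our main theorem treats all level covers at once.

\begin{theorem}\label{thm:main}
Let $g\geq21$, let $\M_\Gamma$ be a level cover of $\M_g$, and let $h<2g-2$. Then every holomorphic map $\M_\Gamma\to\A_h$ is one of the following:
\begin{itemize}
\item constant,
\item equivalent to $J$,
\item equivalent to $P_\chi$, for a character $\chi$ fixed by $\Gamma$.
\end{itemize}
\end{theorem}

In particular no level structure produces a varying abelian variety of dimension less than $g-1$. The theorem fails for $h=2g-2$, as is shown by $P_\chi\times P_{\chi'}$ on a suitable level cover. For many groups the isogeny can be removed.

\begin{theorem}\label{thm:exact}
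In the setting of Theorem~\ref{thm:main}, suppose that $\Gamma$ acts irreducibly on $H_1(S;\F_p)$ for every prime $p$. Then every non-constant holomorphic map $\M_\Gamma\to\A_h$ sends $C$ to $J(C)\times A_0$, for a fixed principally polarized abelian variety $A_0$.
\end{theorem}

This applies to the moduli spaces of even and of odd spin curves. It does not apply to $R_g^{(3)}$, for which we have the following answer to Zhong's conjecture.

\begin{theorem}\label{thm:zhong}
Let $g\geq21$ and $g<h<2g-2$. Every non-constant holomorphic map $R_g^{(3)}\to\A_h$ is equivalent to $J$. However, some of these maps are not the product of $J$ with a constant.
\end{theorem}

The bound $g\geq21$ comes from \S\ref{sec:finite}, and we do not claim that it is optimal. We prove nothing about subgroups that do not contain $\I_g$.

We follow the strategy that Huxford and Schillewaert \cite{HS23}, building on Chen and Salter \cite{CS23}, used for configuration spaces. Faced with too many homomorphisms, they use the Schwarz lemma to restrict the monodromy at the boundary, classify only the homomorphisms that obey this restriction, and finish with a rigidity theorem.

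For maps to $\A_h$, the Schwarz lemma says that Dehn twists act quasi-unipotently. We strengthen this from a single separating twist to the whole group obtained by pushing a one-holed torus around $S$, and show that this group acts virtually unipotently. The obstruction is the degree of the Hodge bundle on a complete curve in the boundary. After normalization this degree is a half-integer, while a slope inequality makes it smaller than $1/2$. The use of Harder--Narasimhan slopes to constrain a variation of Hodge structure on a general curve is due to Landesman and Litt \cite{LL24}.

\subsection{Structure of the paper}

In \S\ref{sec:push} we collect relations in the Torelli group, and in \S\ref{sec:prym} we recall the Prym representations. In \S\ref{sec:homs} we classify the homomorphisms that obey our boundary restrictions. This depends on a theorem about finite images of pushing subgroups, which occupies \S\ref{sec:finite}. In \S\ref{sec:hol} we show that holomorphic maps obey the restrictions, and deduce Theorems~\ref{thm:main}--\ref{thm:zhong}.

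\section{Pushing subgroups of the Torelli group}\label{sec:push}

This section fixes notation and records the relations and generating sets that we use. See \cite{FM12} for background.

A \emph{piece} is a subsurface $B\subset S$ of positive genus with one boundary component, and a \emph{handle} is a piece of genus one. We write $B^c$ for the complementary subsurface and $T_B$ for the twist about $\partial B$. If disjoint pieces $B$ and $B'$ are joined by an arc, then $B+B'$ denotes a regular neighborhood of their union with the arc. We suppress the arc from the notation. For any subsurface $\Sigma$, let $\I(\Sigma)$ be the group of elements of $\I_g$ supported in $\Sigma$.

\subsection{Relations}

Suppose that $B^c$ has genus $k\geq2$, and collapse $B$ to a base point on a closed surface of genus $k$. Pushing $B$ around this surface gives the \emph{pushing subgroup} $\Pi_B\leq\I(B^c)$, which is normal in $\Mod(B^c)$. It is the fundamental group of the unit tangent bundle of the closed surface, and $T_B$ is the class of the fiber. The push of $B$ around another piece $B'$ is
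\[
u(B,B')\coloneqq T_{B+B'}T_B^{-1}T_{B'}^{-1}\in\Pi_B.
\]
Note that $u(B,B')=u(B',B)$.

\begin{lemma}\label{lem:relations}
Let the pieces below be disjoint, and joined to $B$ by disjoint arcs.
\begin{enumerate}[label=(\roman*)]
\item We have $u(B,B_1+B_2)=u(B,B_1)u(B,B_2)$ when $B_1,B_2$ are suitably ordered, and $u(B,B^c)=T_B^{-2}$.
\item Let $\alpha,\beta\in\Pi_B$ be pushes along simple loops that meet only at the base point and cross there. Then $[\alpha,\beta]=(u(B,Y)T_B^2)^{\pm1}$ for a handle $Y$ in a neighborhood of the loops. The exponent depends only on the sign of the crossing, and every $u(B,Y)$ arises in this way.
\item Let $B'$ be a piece and $Y$ a handle. Let $\alpha\in\Pi_B$ be a push along a non-separating simple loop in $Y$. Put $u=u(B,B')$ and $G=\langle u,\I(B'+Y)\rangle$. Then $\alpha^{-1}u\alpha$ is conjugate to $u$ in $G$. Moreover there is $f\in\I(B'+Y)$ such that $\alpha^{-1}f\alpha f^{-1}$ is conjugate to $u^{\pm1}$ in $G$.
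\end{enumerate}
\end{lemma}

\begin{proof}
The first identity in (i) is the lantern relation. The second holds because $\partial(B+B^c)$ bounds a disk.

The two sides of (ii) have the same image in the surface group. So (ii) holds with some $T_B^c$ in place of $T_B^2$. The integer $c$ does not depend on $k$, as the relation takes place in $B+Y$. By (i), the surface relator then lifts to $T_B^{\pm(ck-2)}$. The unit tangent bundle has Euler number $2-2k$, so $c=2$.

For (iii), pushing $B'$ along a curve parallel to $\alpha$, in either direction, conjugates $u$ by $w$ or by $w^{-1}$, where $w$ is one of $\alpha u^{\pm1}$ and $u^{\pm1}\alpha$. This gives the first claim. Now let $f$ push $B'$ along a simple closed curve in $B'+Y$ that crosses $\alpha$ once. Then $f$ inserts a loop around $B'$ into $\alpha$. Thus $\alpha^{-1}f\alpha f^{-1}=(u')^{\pm1}T_B^c$, where $u'$ is $u(B,B')$ for another arc. This commutator also lies in $\Pi_{B'}$, which forces $c=0$. The two arcs differ by a push of $B'$ inside $B'+Y$, so $u'$ is conjugate to $u$ in $G$.
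\end{proof}

By (ii) and (iii), $T_B^2$ is a product of commutators in $\I(B^c)$. Exchanging the roles of $B$ and $B^c$, we get
\begin{equation}\label{eq:sign}
\varepsilon(T_B)=\pm1\quad\text{for every character $\varepsilon$ of $\I(B)$, if $B$ has genus at least $2$.}
\end{equation}

\subsection{Generators}

\begin{theorem}[Johnson \cite{Joh79,Joh85}, Putman \cite{Put12a}]\label{thm:gens}
Let $g\geq3$.
\begin{enumerate}[label=(\roman*)]
\item If $B$ is a piece of genus at least $3$, then $\I(B)$ is generated by the groups $\I(Y)$, where $Y\subset B$ is a piece of genus $2$.
\item The subgroup generated by the separating twists contains $[\I_g,\I_g]$.
\item Given $g$ disjoint handles, $\I_g$ is generated by elements whose supports each meet at most three of them.
\end{enumerate}
\end{theorem}

We also need a consequence of Johnson's finite generating set.

\begin{lemma}\label{lem:pushgens}
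Let $g\geq4$ and let $X$ be a handle. Then $\I_g$ is generated by the groups $\Pi_B$ with $B$ disjoint from $X$.
\end{lemma}

\begin{proof}
Johnson's generators \cite{Joh83} are the odd subchain maps of two chains of curves, and these chains end in the same two curves. By a change of coordinates, $X$ is a neighborhood of those two curves.

Extend either chain to a maximal one. This presents $S$ as a double cover of the sphere, branched over $2g+2$ points of the equator, with $X$ lying over a disk around three consecutive branch points. An odd subchain map is a bounding pair map $T_cT_{c'}^{-1}$. Here $c\cup c'$ lies over a circle separating the northern convex hull of an even set of branch points from the southern convex hull of the remaining ones. One of these two sets contains at most one of the three points under $X$. Delete that point from it, or delete any point if it contains none. The hull of what is left lifts to a piece $B$ disjoint from $X$. The curves $c$, $c'$ and $\partial B$ bound a pair of pants, so $T_cT_{c'}^{-1}\in\Pi_B$.
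\end{proof}

\section{Prym representations}\label{sec:prym}

A \emph{region} is a connected subsurface $P\subseteq S$ whose complement is a union of at most two pieces. Let $\bar P$ be the closed surface obtained by capping $P$ with disks, and let $k$ be its genus. For a finite order character $\chi$ of $H_1(\bar P;\Z)$, put
\[
H(P,\chi)\coloneqq H_1(P;\C_\chi),\qquad H(\bar P,\chi)\coloneqq H_1(\bar P;\C_\chi).
\]
The second space is the quotient of the first by the boundary classes. It has dimension $2k-2$ if $\chi\neq1$. The stabilizer of $\chi$ in $\Mod(P)$ acts on both spaces up to scalars. If $P$ is a piece, we make the action linear by fixing the coefficients along $\partial P$. In all cases a finite index subgroup acts linearly.

We say that a property holds \emph{virtually} if it holds for all sufficiently small finite index subgroups. We call $\chi$ \emph{real} if $\chi^2=1$. The next statement follows from Looijenga's computation of the Zariski closure of the monodromy of an abelian cover.

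\begin{theorem}[\cite{Loo97}]\label{thm:looijenga}
Let $k\geq3$. The representations $H(\bar P,\chi)$ are virtually irreducible, and no two are virtually isomorphic. If $\chi$ is real, then the image is virtually Zariski dense in $\Sp(H(\bar P,\chi))$.
\end{theorem}

For a piece $Y\subset P$, let $l_Y$ be the class of $\partial Y$. It is defined up to a root of unity, and $T_Y$ acts as a transvection along $l_Y$. The long exact sequence of a pair gives two facts about $H(\bar P,\chi)$. First, $l_Y\neq0$ exactly when $\chi$ is non-trivial on both $Y$ and its complement. Second, the non-zero classes $l_Y$ of $k$ disjoint handles satisfy a single linear relation, which involves all of them.

\begin{lemma}\label{lem:generate}
Let $k\geq3$ and let $\chi\neq1$ be real. A virtually invariant subspace $W\subseteq H(P,\chi)$ is either contained in the span of the boundary classes or equal to $H(P,\chi)$.
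\end{lemma}

\begin{proof}
Suppose that $W$ is not contained in that span. Then $W$ surjects onto $H(\bar P,\chi)$. Let $P'\subseteq P$ be a piece of genus $k$, and decompose it into handles $Y$ on each of which $\chi$ is non-trivial. Applying a power of $T_Y$ to $W$ shows that $l_Y\in W$. Hence $l_{P'}\in W$. This suffices if $P$ has at most one boundary component. If it has two, with classes $l$ and $l'$, then $l_{P'}=l\pm l'$. Both signs occur, because the arc cut out to form $P'$ can be rerouted along a loop on which $\chi=-1$.
\end{proof}

\section{Classification of homomorphisms $\Mod_g(\ell)\to\Sp(V)$}\label{sec:homs}

In this section $g\geq21$ and $\Gamma=\Mod_g(\ell)$ with $4\mid\ell$. For a piece $Z$ we put $\Gamma_Z=\Gamma\cap\Mod(Z)$. Let $V_\Z$ be a lattice with a non-degenerate alternating form, and let $V=V_\Z\otimes\C$.

\begin{definition}[\textbf{Admissible homomorphism}]
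A homomorphism $\rho\colon\Gamma\to\Sp(V_\Z)$ is \emph{admissible} if the following hold for every handle $X$.
\begin{enumerate}[label=(A\arabic*)]
\item The Zariski closure of $\rho(\Gamma)$ has semisimple identity component.
\item There is $n\geq1$ with $\rho(T_X)^n=\exp(nN_X)$, where $N_X^2=0$ and the real quadratic form $\langle v,N_Xv\rangle$ is semidefinite.
\item Let $L_X$ be the image of $N_X$. Then $\Pi_X$ acts through a finite group on
\[
\Gr_XV\coloneqq L_X\oplus(L_X^\perp/L_X)\oplus(V/L_X^\perp).
\]
\end{enumerate}
\end{definition}

The aim of this section is the following classification.

\begin{theorem}\label{thm:homs}
Let $\rho$ be admissible with infinite image, and suppose that $\dim V<4g-4$. Then there are a real character $\chi$, possibly trivial, and a virtually equivariant injection $H(S,\chi)\to V$.
\end{theorem}

Fix such a $\rho$. We will use Theorem~\ref{thm:finite}, whose proof is independent of this section. It says that $\Pi_X$ acts on $\Gr_XV$ through an abelian group, and that $T_X^2$ and all the $u(X,B)$ act trivially there. In particular $\rho(T_X)^2=\exp(2N_X)$.

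\subsection{The images of separating twists}

Fix a handle $X$, and write $Z=X^c$, $L=L_X$ and $U=L^\perp/L$. By (A2), $\Gamma_Z$ preserves a lattice and a definite form on $V/L^\perp$, so it acts there through a finite group.

Let $\chi$ be a character of $\Pi_X$. By the Gysin sequence, $H^1(\Pi_X;\C_\chi)$ vanishes if $\chi(T_X)\neq1$, and is pulled back from $\pi_1(\bar Z)$ otherwise. So the restriction to $\Pi_X$ of the class of the extension
\[
0\to U\to V/L\to V/L^\perp\to0
\]
amounts to a collection of linear maps
\[
\varphi_\chi\colon H(\bar Z,\chi)\to\Hom(V/L^\perp,U),
\]
where $\varphi_\chi$ takes values in the $\chi^{-1}$-eigenspace of $\Pi_X$. Since this is an extension of $\Gamma_Z$-modules, $\varphi_\chi$ is equivariant for the stabilizer of $\chi$ in $\Gamma_Z$. For a handle $Y\subset Z$, the map $V/L^\perp\to U$ induced by $\rho(u(X,Y))-1$ is $\sum_\chi\varphi_\chi(l_Y)$.

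\begin{lemma}\label{lem:rank}
For every handle $X$ we have $\rk N_X\leq1$.
\end{lemma}

\begin{proof}
Let $v\in V/L^\perp$ be an eigenvector of $\Pi_X$, and suppose that all the maps $x\mapsto\varphi_\chi(x)(v)$ vanish. Then $v$ has a lift $\tilde v$ such that $L+\C\tilde v$ is $\Pi_X$-invariant. This is an extension of a character by a sum of characters. By the description of $H^1$ above, $T_X^2$ acts trivially on it. Thus $\tilde v\in\ker N_X=L^\perp$, which is absurd.

It follows that $V/L^\perp$ embeds in the direct sum, over $\chi$, of the spaces of virtually equivariant maps $H(\bar Z,\chi)\to U$. By Theorem~\ref{thm:looijenga}, $\dim U\geq(2g-4)\rk N_X$. Hence $\dim V\geq(2g-2)\rk N_X$.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $P$ be a piece of genus at least $3$. Virtually, at most one composition factor of the $\Gamma_P$-module $V$ has the form $H(\bar P,\chi)$ with $\chi\neq1$, counting multiplicity. If there is one, then $\chi$ is real.
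\end{lemma}

\begin{proof}
If $\chi$ occurs then so does $\bar\chi$. So if the lemma fails, there are two factors whose characters are either complex conjugate or both real. In both cases there is a handle $Y\subset P$ such that the two characters are non-trivial on $Y$ and on $P-Y$. For two real characters this follows from Witt's theorem over $\F_2$. Then $N_Y$ is non-zero on both factors, contradicting Lemma~\ref{lem:rank}.
\end{proof}

\begin{lemma}\label{lem:local}
Let $X$ and $Y$ be disjoint handles such that $\rho(u(X,Y))\notin\exp(\C N_X)$, and let $Z=X^c$. Then there are a real character $\chi$ of $H_1(Z;\Z)$, non-trivial on $Y$, and a linear map $\varphi\colon H(Z,\chi)\to V$ such that
\[
\ker\varphi\subseteq\C l_Z\qquad\text{and}\qquad\rho(f)\varphi=\pm\varphi f\quad\text{for all }f\in\Gamma_Z.
\]
\end{lemma}

\begin{proof}
The element $u=u(X,Y)$ is trivial on $\Gr_XV$ but not on $V$. So $L\neq0$, and $L$ is a rational line. A symplectic map that is trivial on $V/L$ and on $L$ is a transvection along $L$. Hence $u$ is non-trivial on $V/L$, and $\varphi_\chi(l_Y)\neq0$ for some $\chi$. This $\chi$ is non-trivial on $Y$. It is real by Lemma~\ref{lem:unique}, so $\Gamma_Z$ fixes it.

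Twist $V$ by the sign character through which $\Gamma_Z$ acts on $L$. Then $\varphi_\chi$ embeds $E=H(\bar Z,\chi)$ equivariantly in $U$, and the preimage of $E$ in $L^\perp$ is an extension of $E$ by the trivial module. Since $\Pi_X$ acts on $E$ by $\chi\neq1$, restriction gives an injection
\[
H^1(\Gamma_Z;E^*)\hookrightarrow H^1(\Pi_X;E^*)^{\Gamma_Z}=\Hom_{\Gamma_Z}(E,E^*)\cong\C.
\]
The module $H(Z,\chi)$ is another extension of $E$ by the trivial module, and it does not split, by Lemma~\ref{lem:generate}. So our extension is its pushout by a scalar. This gives $\varphi$.
\end{proof}

The proof of Theorem~\ref{thm:homs} now divides according to whether the hypothesis of Lemma~\ref{lem:local} ever holds.

\subsection{The Jacobian case}

\begin{lemma}\label{lem:jacobian}
Suppose that $\rho(u(X,Y))\in\exp(\C N_X)$ for all disjoint handles $X,Y$ and all arcs. Then there is a virtually equivariant injection $H_1(S;\C)\to V$.
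\end{lemma}

\begin{proof}
We first show that every $N_X$ vanishes. Suppose that $N_X\neq0$. By Lemma~\ref{lem:relations}(ii), the commutators in $\rho(\Pi_X)$ lie in the central group $\exp(\C N_X)$. They define an alternating form on $H_1(X^c)$. This form is $\Gamma_{X^c}$-invariant, so it is a multiple of the intersection form. Hence $\rho(u(X,Y))$ is independent of $Y$ and of the arc, and Lemma~\ref{lem:relations}(i) gives
\[
\rho(u(X,Y))=\exp\Big({-\tfrac{2}{g-1}}N_X\Big).
\]
This formula also holds when $N_X=0$. Since $u(X,Y)=u(Y,X)$, disjoint handles have $N_X=N_Y$. The disjointness graph of handles is connected, because each Lickorish generator moves at most two of $g$ standard handles. So $N_X$ is independent of $X$, and therefore commutes with $\rho(\Gamma)$. By (A1) it is zero.

Thus $V=\Gr_XV$, and $\rho(T_{X+B})=\rho(T_X)\rho(T_B)$ for every piece $B$ disjoint from $X$. The group $\Pi_B$ is generated by pushes that avoid $X$ and pushes supported in $X+B$. The former commute with $T_X$, and the latter commute with $T_{X+B}$ and $T_B$. So $\rho(T_X)$ is central in $\rho(\I_g)$, by Lemma~\ref{lem:pushgens}. The image of any separating twist is a product of such elements. By Theorem~\ref{thm:gens}(ii), $\rho(\I_g)$ is nilpotent. It is normal in $\rho(\Gamma)$, so it is finite by (A1).

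Pass to a finite index subgroup with torsion-free image. There $\rho$ factors through a finite index subgroup of $\Sp_{2g}(\Z)$. By superrigidity \cite{BMS67}, it virtually agrees with an algebraic representation of $\Sp_{2g}$. This representation is non-trivial, and the only non-trivial irreducible one of dimension less than $4g$ is the standard one.
\end{proof}

\subsection{The Prym case}

\begin{lemma}\label{lem:prymcase}
Suppose that $\rho(u(X,Y))\notin\exp(\C N_X)$ for some disjoint handles $X,Y$. Then there is a virtually equivariant injection $H(S,\chi)\to V$ for some real $\chi\neq1$.
\end{lemma}

\begin{proof}
Let $\chi$ be the character on $Z=X^c$ given by Lemma~\ref{lem:local}. Decompose $Z$ into handles $Y_2,\dots,Y_g$ on each of which $\chi$ is non-trivial, and write $l_i=l_{Y_i}$. Below, $i$ and $j$ are distinct indices in $\{2,\dots,6\}$.

On $H(\bar Z,\chi)$ the operator $u(Y_i,Y_g)-1$ has image spanned by $l_i$ and $l_g$, so it has rank two. Hence $\rho(u(Y_i,Y_g))\notin\exp(\C N_{Y_i})$. Lemma~\ref{lem:local} provides a real character $\chi_i$ on $Y_i^c$, non-trivial on $Y_g$, and a map $\varphi_i\colon H(Y_i^c,\chi_i)\to V$. By Lemma~\ref{lem:unique}, we have $\chi_i=\chi$ on $(X+Y_i)^c$ and $\chi_i=\chi_j$ on $(Y_i+Y_j)^c$. So $\chi$ extends to a character on $S$ that restricts to every $\chi_i$.

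Put $H=H(S,\chi)$. Inclusion identifies $H(Y_i^c,\chi)$ with the hyperplane $l_i^\perp\subset H$, and $H(S-Y_i-Y_j,\chi)$ with $l_i^\perp\cap l_j^\perp$. Each $\varphi_i(l_g)$ is a non-zero vector of the line $L_{Y_g}$. Rescale the $\varphi_i$ so that these vectors are equal. The subspace of $l_i^\perp\cap l_j^\perp$ on which $\varphi_i=\varphi_j$ is virtually invariant and contains $l_g$. By Lemma~\ref{lem:generate} it is the whole space. So $\varphi_2$ and $\varphi_3$ define a map
\[
\Phi\colon H=l_2^\perp+l_3^\perp\to V.
\]
For $i>3$ the vectors $l_2,l_3,l_i$ are independent, so $l_i^\perp$ is spanned by its intersections with $l_2^\perp$ and $l_3^\perp$. Thus $\Phi$ extends every $\varphi_i$.

By Theorem~\ref{thm:gens}(iii), $\I_g$ is generated by elements $f$ that are supported in some $S-Y_i-Y_j$. For such $f$ we have $\rho(f)\Phi=\pm\Phi f$ on $l_i^\perp$ and on $l_j^\perp$. The two signs agree, because $\Phi\neq0$ on the intersection. Hence $\rho(f)\Phi=\pm\Phi f$ on $H$ for all $f\in\I_g$.

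The Zariski closure of $\I_g$ in $\Sp(H)/\{\pm1\}$ is normal by Theorem~\ref{thm:looijenga}. It contains a transvection, so it is everything. Therefore $\Phi$ is injective, and $\Phi(H)$ is an irreducible $\I_g$-submodule of dimension $2g-2$. There is no room in $V$ for a second one, so $\Phi(H)$ is $\Gamma$-invariant. For $f\in\Gamma$, the operator $f^{-1}\Phi^{-1}\rho(f)\Phi$ commutes with $\I_g$ up to sign, so it is a scalar. By (A1) this scalar virtually has determinant one. It is then a root of unity of bounded order, so it is virtually trivial.
\end{proof}

Lemmas~\ref{lem:jacobian} and~\ref{lem:prymcase} together prove Theorem~\ref{thm:homs}.

\section{Finite images of pushing subgroups}\label{sec:finite}

This section supplies the result that we used in \S\ref{sec:homs}. All representations are complex.

\begin{theorem}\label{thm:finite}
Let $g\geq21$ and let $X$ be a handle. Let $W$ be a representation of $\I(X^c)$ with $\dim W<4g-4$, in which $\Pi_X$ has finite image. Then this image is abelian, and $T_X^2$ and all the $u(X,B)$ act trivially.
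\end{theorem}

The proof is an induction in which the genus drops by two and the dimension is halved. Restriction to complementary subsurfaces is also the basis of Korkmaz's work on representations of $\Mod_g$ \cite{Kor11}.

For a piece $B$ inside a region $\Sigma$, let $\Pi_B(\Sigma)$ be the group of pushes of $B$ within $\Sigma$. Let $K_B(\Sigma)$ be the subgroup generated by $T_B^2$ and by those $u(B,B')$ for which $\partial B'$ and the arc lie in $\Sigma$. Both groups are normal in $\I(\Sigma-B)$. A \emph{handle loop} is an element $u(B,Y)$, where $Y$ is a handle and $B+Y\subset\Sigma$.

\subsection{When the handle loops act trivially}

\begin{lemma}\label{lem:heisenberg}
Let $\Sigma-B$ have genus $k\geq2$, and let $W$ be a representation of $\I(\Sigma-B)$ with $\dim W<2^k$. Suppose that $T_B$ acts by a scalar and that all handle loops act trivially. Then $T_B^2$ acts trivially and $\Pi_B(\Sigma)$ has abelian image. If this image is finite, then $K_B(\Sigma)$ acts trivially.
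\end{lemma}

\begin{proof}
The surface $\Sigma/B$ has at most two boundary components. Its fundamental group is therefore generated by $2k$ or $2k+1$ simple loops, any two of which meet only at the base point and cross there. Let $\zeta$ be the scalar by which $T_B^2$ acts. By Lemma~\ref{lem:relations}(ii), the commutator of any two pushes acts by $\zeta^{\pm n}$, where $n$ is their algebraic intersection number.

Let $\alpha_i,\beta_i$ be standard generators of the $k$ handles. The $\alpha_i$ commute on $W$. If $\zeta\neq1$, then applying products of the $\beta_i$ to a joint eigenvector gives $2^k$ different joint eigenvalues. So $\zeta=1$ and the image is abelian.

If the image is finite, then $W$ is a sum of characters of $\Pi_B(\Sigma)$, which are permuted by $\I(\Sigma-B)$. Let $B'$ be a piece complementary to $\Sigma$. Push $B'$ along a curve that crosses $\alpha_i$ once and misses the other $\alpha_j$. As in Lemma~\ref{lem:relations}(iii), this multiplies the image of $\alpha_i$ by $u(B,B')^{\pm1}$. It fixes the images of $u(B,B')$ and of the other $\alpha_j$. A character that is non-trivial on $u(B,B')$ would thus have $2^k$ translates. So $u(B,B')$ acts trivially, and Lemma~\ref{lem:relations}(i) finishes the proof.
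\end{proof}

\subsection{The induction}

\begin{proposition}\label{prop:halving}
Let $\Sigma$ be either $S$ or a piece containing $X$, and suppose that $\Sigma-X$ has genus $k\geq2j+8$, where $j\geq0$. Let $W$ be a representation of $\I(\Sigma-X)$ with $\dim W<2^{j+1}$, in which $\Pi_X(\Sigma)$ has finite image. Then $K_X(\Sigma)$ acts trivially.
\end{proposition}

\begin{proof}
A finite group that is trivial on all composition factors acts trivially, so we may assume that $W$ is irreducible. By Lemma~\ref{lem:heisenberg} it is enough to show that the handle loops act trivially. They are commutators by Lemma~\ref{lem:relations}(iii), which settles $j=0$. Now let $j\geq1$, and suppose that some handle loop acts non-trivially. Put $D=S-\Sigma$, which may be empty. The central elements $T_X$ and $T_D$ act by scalars.

\medskip
\textbf{Claim 1:} Let $Y\subset\Sigma-X$ be a piece of genus $2$, and let $R$ be the span of the spaces $(\kappa-1)W$ for $\kappa\in K_X(\Sigma-Y)$. Then $\I(Y)$ acts on $R$ by scalars.
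\medskip

By Schur's lemma, it suffices to show that $R$ is zero or irreducible under $\I(\Sigma-Y-X)$. Otherwise $R$ has a composition factor $W'$ of dimension less than $2^j$. The group $K_X(\Sigma-Y)$ has finite image and fixes no non-zero vector of $R$, so it acts non-trivially on $W'$. On the other hand, each handle loop of $\Sigma-Y$ lies in a piece $\Sigma'\subseteq\Sigma-Y$ for which $\Sigma'-X$ has genus $k-2$. By induction it acts trivially on $W'$. This contradicts Lemma~\ref{lem:heisenberg} and proves the claim.

If $T_X^2$ acted non-trivially, then $R=W$ for every $Y$. Lemma~\ref{lem:relations}(iii) would then make all handle loops trivial. So $T_X^2$ acts trivially.

For a piece $B\subset\Sigma-X$ joined to $X$ by an arc in $\Sigma$, put
\[
u_B=u(X,B),\qquad R_B=(u_B-1)W,\qquad B^*=(X+B)^c.
\]
Elements supported in $B$ or in $B^*$ commute with $u_B$, so they preserve $R_B$. Claim 1 and Theorem~\ref{thm:gens}(i) show that
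\begin{equation}\label{eq:scalar}
\text{$\I(P)$ acts on $R_B$ by scalars, for every piece $P$ of genus $\geq2$ in $B$ or in $B^*\cap\Sigma$.}
\end{equation}
By Lemma~\ref{lem:relations}(i) and our assumption, there is a piece $B_1\subset\Sigma-X$ of genus $3$ or $4$ with $R_{B_1}\neq0$.

\medskip
\textbf{Claim 2:} If the genus of $B$ is between $3$ and $k-3$, then $u_B^2$ acts trivially.
\medskip

We have $u_B=T_{B^*}T_X^{-1}T_B^{-1}$, and the factors commute. Since $u_B$ has finite order on $W$, it suffices to show that $T_B^2$ and $T_{B^*}^2$ are trivial on $R_B$. For $T_B$ this follows from \eqref{eq:sign} and \eqref{eq:scalar}. The same is true of $T_{B^*}$ if $D$ is empty.

Otherwise, consider pushing $D$ within $B^*$. By \eqref{eq:scalar} and Lemma~\ref{lem:relations}(iii), its handle loops act trivially on $R_B$. In the case $B=B_1$, Lemma~\ref{lem:heisenberg} applies because $\dim W<2^{k-4}$, and shows that the scalar $T_D^2$ is $1$. For general $B$, write $B^*=D+P$. Then $T_{B^*}=u(D,P)T_DT_P$, where $u(D,P)$ is trivial on $R_B$ and $T_P$ acts there by $\pm1$. This proves the claim.

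\medskip
Choose a piece $B_2\subset B_1^*\cap\Sigma$ of genus $3$, and let $B_3=(X+B_1+B_2)^c$. As $k\geq10$, the genus of $B_3\cap\Sigma$ is at least $3$. Let $u_i$ be the image of $u(X,B_i)$. By Claim 2 and Lemma~\ref{lem:relations}(i), the $u_i$ have square $1$ and product $1$. So they commute.

\medskip
\textbf{Claim 3:} Let $\{a,b,c\}=\{1,2,3\}$ with $a\neq3$. Let $\alpha$ be a push of $X$ along a non-separating simple loop in a handle $Y\subset B_c\cap\Sigma$. If $u_av=u_bv=-v$, then
\[
u_a(\alpha v)=-\alpha v\qquad\text{and}\qquad u_b(\alpha v)=\alpha v.
\]

Let $R$ be the $(-1)$-eigenspace of $u_b$. By \eqref{eq:scalar}, applied to $B_b$ if $b\neq3$ and to $B_1+B_2$ if $b=3$, the group $\I(B_a+Y)$ acts on $R$ by scalars. So the group $G$ of Lemma~\ref{lem:relations}(iii) preserves $R$, and all $G$-conjugates of $u_a$ agree on $R$. Hence $\alpha^{-1}u_a\alpha v=-v$, which is the first equation. Let $f$ be as in that lemma, and let $\mu$ be the scalar by which it acts on $R$. Then $f\alpha v=-\mu\alpha v$. Since $f$ commutes with $u_b$, the component of $\alpha v$ in $R$ vanishes. This is the second equation.

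\medskip
Since $u_1\neq1$, there is $v\neq0$ with $u_1v=u_2v=-v$ or with $u_1v=u_3v=-v$. In the second case, Claim 3 produces a non-zero vector of the first kind. In the first case, Claim 3 for $(a,b)=(1,2)$ gives $u_1\alpha v=-\alpha v$, while for $(a,b)=(2,1)$ it gives $u_1\alpha v=\alpha v$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Apply Proposition~\ref{prop:halving} with $\Sigma=S$, $k=g-1$ and $j=\lfloor(g-9)/2\rfloor$. For $g\geq21$ we have $2^{j+1}\geq4g-4$, so $K_X(S)$ acts trivially. The image of $\Pi_X$ is then abelian, by the first paragraph of the proof of Lemma~\ref{lem:heisenberg}.
\end{proof}

\section{Classification of holomorphic maps}\label{sec:hol}

We now show that holomorphic families have admissible monodromy, and then prove the theorems of the introduction. Until \S\ref{sec:proofs} we keep $\Gamma=\Mod_g(\ell)$ with $4\mid\ell$ and $g\geq21$, so that $\M=\M_\Gamma$ is a smooth quasi-projective variety.

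By a \emph{variation} we mean a polarized integral variation of Hodge structure of types $(1,0)$ and $(0,1)$, or equivalently a family of polarized abelian varieties. Its \emph{Hodge bundle} is its $(1,0)$ part. We use the following standard facts about variations over a smooth quasi-projective base.
\begin{enumerate}[label=(H\arabic*)]
\item The Zariski closure of the monodromy has semisimple identity component. The flat maps between two variations form a Hodge structure of weight zero. In particular, a variation with finite monodromy is constant on a finite cover \cite{Del71,Sch73}.
\item The isotypic decomposition $\bigoplus W_i\otimes M_i$ of the complex local system is compatible with the Hodge decomposition. Here each $W_i$ is an irreducible complex variation and each $M_i$ is a constant complex Hodge structure \cite[Proposition 1.13]{Del87}.
\item Over a compact curve, the Hodge bundle $F$ is nef, and it has degree zero only if the monodromy is finite. Every subbundle of $F\oplus F^*$ that is invariant under the Higgs field has degree at most zero \cite{Sim92}.
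\end{enumerate}

\subsection{Constraining the homomorphisms}

\begin{theorem}\label{thm:admissible}
The monodromy of a variation of rank $2h<4g-4$ on $\M$ is admissible.
\end{theorem}

Let $V$ be such a variation, with Hodge bundle $F$. Condition (A1) is part of (H1). Condition (A2) is the monodromy theorem, which comes from the Schwarz lemma, together with the polarization of the limit mixed Hodge structure \cite{Sch73}. It holds for every piece $B$. It remains to prove (A3).

Let $\M^{ct}\supset\M$ be the smooth variety of curves of compact type with level $\ell$ structure. Its boundary has normal crossings. A piece $B$ determines a boundary divisor $\Delta_B$, with meridian $T_B$.

We recall how $V$ behaves along the open stratum of $\Delta_B$ \cite{Sch73,FC90}. On the punctured normal bundle, $U=L_B^\perp/L_B$ is a variation, and its Hodge bundle $F_U$ is flat along the fibers. On a finite cover of $\M$ where the local monodromy is unipotent, $F$ extends over the boundary. Its restriction to the boundary has graded pieces $F_U$ and the flat bundle $V/L_B^\perp$. The reduced boundary of this cover is \'etale over the open stratum.

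The period map is algebraic and extends to a map from $\M^{ct}$ to the Satake compactification \cite{Bor72}. The ample Hodge class pulls back to a $\Q$-line bundle $\LL$ on $\M^{ct}$. It agrees with the determinant of the extension just described, and it has non-negative degree on complete curves.

Let $\lambda$ be the corresponding line bundle for $J$. By theorems of Hain \cite{Hai95} and Putman \cite{Put12b}, $\lambda$ spans the rational Picard group of $\M$ when $g\geq5$. Fix an algebraic isomorphism $(\det F)^{\otimes n}\cong\lambda^{\otimes m}$ on $\M$, with $n\geq1$. Its orders along the boundary give
\begin{equation}\label{eq:class}
\LL=\frac mn\lambda-\sum b_B\Delta_B,\qquad b_B\in\Q.
\end{equation}

Suppose that $B^c$ has genus $k\geq2$. Take a curve $C$ of genus $k$, and attach a fixed pointed curve to it at a moving point. This gives a complete curve $C$ in $\Delta_B$. The normal bundle of $\Delta_B$ restricts to the tangent bundle of $C$, and the fundamental group of its circle bundle maps onto $\Pi_B$. Since $\lambda$ is trivial on $C$,
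\begin{equation}\label{eq:degree}
\deg(\LL|_C)=b_B(2k-2).
\end{equation}
Hence $b_B\geq0$. If $b_B=0$, then (H3) shows that $\Pi_B$ has finite image on $\Gr_BV$. So we must show that $b_X=0$ for every handle $X$.

\begin{lemma}\label{lem:half}
If $B$ and $B^c$ both have genus at least $2$, then $2b_B\in\Z$.
\end{lemma}

\begin{proof}
Normalized abelian differentials give an $\I_g$-invariant trivialization of $\lambda$ on $\T_g$, which remains a trivialization along the compact type boundary. Take its $m$th power, view this as a section of $(\det F)^{\otimes n}$, and let $s$ be an $n$th root on $\T_g$. Then $\I_g$ acts on $s$ by a character $\varepsilon$, and $\varepsilon(T_B)=\pm1$ by \eqref{eq:sign}.

Let $t$ be a local equation for $\Delta_B$, and let $\eta$ be the determinant of $T_B$ on a fiber of $F_U\oplus V/L_B^\perp$. On a local cyclic cover, the extension of $\det F$ has a frame $e$ that is multiplied by $\eta^{\pm1}$ as $t$ goes around $0$. By \eqref{eq:class}, $s$ is a unit times $t^{-b_B}e$. Comparing monodromies, it suffices to show that $\eta=\pm1$.

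Restrict $U$ to the locus where the pointed curve on the side of $B$ is fixed. The fundamental group of the punctured normal bundle over this locus is $\Gamma_{B^c}$. Decompose $U=\bigoplus W_i\otimes M_i$ as in (H2).

If $W_i$ has one Hodge type, then the $(1,0)$ part of $W_i\otimes M_i$ is invariant under $\I(B^c)$. So $T_B$ has determinant $\pm1$ on it, by \eqref{eq:sign}. The same applies to $V/L_B^\perp$.

If $W_i$ has two Hodge types, then $M_i$ has only one, and the $(1,0)$ part has the form $W_i'\otimes M_i$. The group $\I(B)$ commutes with $\Gamma_{B^c}$, so it acts through $M_i$ and preserves this subspace. Again \eqref{eq:sign} gives determinant $\pm1$.
\end{proof}

To bound $b_B$ from above, we use the fact that $U$ persists as $C$ deforms. Put $\sigma=(2k-2)/(3k-2)$. The next lemma is closely related to the work of Ein and Lazarsfeld on Picard bundles \cite{EL92}. We include a proof.

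\begin{lemma}\label{lem:semistable}
The restriction $\Omega$ of the cotangent bundle of $\M_{k,1}$ to a fiber $C$ of $\M_{k,1}\to\M_k$ is semistable of slope $\sigma$.
\end{lemma}

\begin{proof}
Let $K$ be the canonical bundle of $C$ and let $Q=H^0(K^2)$. There is an extension
\[
0\to Q\otimes\OO\to\Omega\to K\to0,
\]
whose class is the identity of $Q$ under Serre duality. So $\Omega$ has slope $\sigma$.

Let $E\subseteq\Omega$ be a subbundle of rank $r$ and positive degree. Its image in $K$ is $K(-D)$ for an effective divisor $D$. The kernel $E_0$ is a subbundle of $Q\otimes\OO$, of degree $-e\leq0$. Let $Q_0\subseteq Q$ be the smallest subspace with $E_0\subseteq Q_0\otimes\OO$. As $E_0^*$ is globally generated,
\[
\dim Q_0\leq h^0(E_0^*)\leq e+r-1.
\]
The induced extension of $K(-D)$ by $(Q/Q_0)\otimes\OO$ splits. By Serre duality, this means that $H^0(K^2(-D))\subseteq Q_0$. Thus $3k-3-\deg D\leq e+r-1$, and
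\[
\deg E=2k-2-\deg D-e\leq r-k\leq\sigma r.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:slope}
If $B^c$ has genus $k\geq2$, then $2b_B\leq h/(3k-2)$.
\end{lemma}

\begin{proof}
The variation $U$ is defined on a finite \'etale cover of $\M_{k,1}$. We work on a component of the preimage of $C$, and divide all degrees by its degree over $C$. Semistability is preserved by this pullback.

Let the Harder--Narasimhan quotients of $F_U$ have ranks $r_i$, slopes $s_i$ and degrees $d_i=r_is_i$. By (H3), $s_i\geq0$. Write $F_{>\tau}$ and $F_{\geq\tau}$ for the steps of the filtration. The derivative of the period map, taken in all directions of $\M_{k,1}$, is a map
\[
\Omega^*\otimes F_U\otimes F_U\to\OO.
\]
By Lemma~\ref{lem:semistable}, all slopes of $\Omega^*\otimes F_{>\tau}\otimes F_{\geq\sigma-\tau}$ are positive, so the map vanishes on this subbundle. In particular $F_{>\tau}\oplus(F_{\geq\sigma-\tau})^\perp$ is invariant under the Higgs field along the curve. By (H3),
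\[
\sum_{s_i>\tau}d_i\leq\sum_{\sigma-s_i>\tau}d_i.
\]
Taking $\tau=\sigma$ shows that all $s_i\leq\sigma$. Integrating over $0\leq\tau\leq\sigma$ then gives $2\sum d_is_i\leq\sigma d$, where $d=\sum d_i$. The Cauchy--Schwarz inequality gives $d^2\leq h\sum r_is_i^2=h\sum d_is_i$. Hence $d\leq\sigma h/2$. Finally, $d=b_B(2k-2)$ by \eqref{eq:degree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:admissible}]
If $B$ has genus $2$ or $3$, then $3k-2\geq3g-11>h$. So $b_B=0$ by Lemmas~\ref{lem:half} and~\ref{lem:slope}.

Now let $X$ be a handle, and let $B$ be a disjoint piece of genus $2$. Take an elliptic curve $E$. Attach a fixed curve of genus $g-3$ at the origin, and a fixed curve of genus $2$ at a moving point. This gives a complete curve $E$ in $\Delta_B\cap\Delta_{X+B}$, on which both normal bundles have degree $-1$ and $\lambda$ is trivial. It meets $\Delta_X$ once and transversally, when the two points collide. Therefore
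\[
0\leq\deg(\LL|_E)=b_B+b_{X+B}-b_X=-b_X.
\]
So $b_X=0$, and (A3) holds.
\end{proof}

\subsection{Classifying the holomorphic maps}\label{sec:proofs}

We return to an arbitrary level cover $\M_\Gamma$. By the congruence subgroup property for $\Sp_{2g}(\Z)$ \cite{BMS67}, $\Gamma$ contains some $\Mod_g(\ell)$ with $4\mid\ell$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V$ be the variation of a non-constant map. By (H1) it has infinite monodromy. Theorems~\ref{thm:admissible} and~\ref{thm:homs} give a virtually equivariant injection $H(S,\chi)\to V$ with $\chi$ real. The representation $H(S,\chi)$ is the monodromy of $J$ if $\chi=1$, and of $P_\chi$ otherwise.

Since $\dim V<4g-4$, the virtually equivariant maps $H(S,\chi)\to V$ form a line, which is defined over $\Q$. By (H1) this line is a Hodge structure of weight zero, so it has type $(0,0)$. Thus over a finite cover, the image $V_0$ is a rational subvariation isomorphic to that of $J$ or $P_\chi$.

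Two distinct virtually irreducible submodules of dimension at least $2g-2$ do not fit in $V$. So $\Gamma$ preserves $V_0$, and it fixes $\chi$ by Theorem~\ref{thm:looijenga}. The orthogonal complement $V_1$ of $V_0$ is then a variation on $\M_\Gamma$ of rank less than $2g-2$. By Theorems~\ref{thm:admissible} and~\ref{thm:homs} again, it has finite monodromy. So over a finite cover, the family is isogenous to the product of $J$ or $P_\chi$ with a constant abelian variety.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Keep the notation above. The hypothesis for $p=2$ forces $\chi=1$. By Schur's lemma, the rational $\Gamma$-module underlying $V_0$ is $H_1(S;\Q)$ twisted by a sign character. The hypothesis implies that every invariant lattice is a multiple of $H_1(S;\Z)$. So $V_0\cap V_\Z$ is $H_1(S;\Z)$ with $m$ times its principal polarization, for some $m\geq1$. Its discriminant group is $(\Z/m)^{2g}$.

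As $V_\Z$ is unimodular, this is also the discriminant group of $V_1\cap V_\Z$, a lattice of rank less than $2g$. Hence $m=1$, and each fiber splits as a principally polarized product $J(C)\times A_0$. The factor $A_0$ is constant, because $V_1$ has finite monodromy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zhong}]
Let $a\in H_1(S;\Z)$ be a primitive class whose reduction modulo $3$ defines the triple cover. The group $\Gamma$ stabilizes this reduction, at least up to sign. It surjects onto $\Sp_{2g}(\F_2)$, so it fixes no real $\chi\neq1$. The first assertion now follows from Theorem~\ref{thm:main}.

For the second, consider the $\Gamma$-invariant lattice
\[
\Lambda=\{x\in H_1(S;\Z):\langle x,a\rangle\equiv0\bmod3\}.
\]
Its discriminant group $\Lambda^\vee/\Lambda$ is a symplectic plane over $\F_3$. The group $\Gamma$ preserves the line $H_1(S;\Z)/\Lambda$ in this plane. So it acts through a Borel subgroup of $\SL_2(\F_3)$, which is cyclic of order $6$.

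Let $E$ be the elliptic curve with $\Aut(E)\cong\Z/6$, and let $\Lambda'$ be $H_1(E;\Z)$ with three times its intersection form. Then $\Aut(E)$ acts on $\Lambda'^\vee/\Lambda'=E[3]$ as a Borel subgroup as well. Choose an anti-isometry of the two discriminant groups that matches these subgroups. It determines a homomorphism $\Gamma\to\Aut(E)$. Its graph determines a $\Gamma$-invariant unimodular lattice containing $\Lambda\oplus\Lambda'$.

With the Hodge structure of $J(C)\times E$, this lattice defines a holomorphic map $R_g^{(3)}\to\A_{g+1}$. Multiplying by a constant gives a map to $\A_h$ for each $h>g$. For very general $C$, the fiber has a unique abelian subvariety isogenous to $J(C)$, and the polarization has type $(1,\dots,1,3)$ on it. So the fiber is not a product $J(C)\times A_0$ of principally polarized abelian varieties.
\end{proof}

\end{document}
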